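\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cZ{{\mathcal Z}}
\def\fm{{\mathfrak m}}
\def\fa{{\mathfrak a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Birational sections over function fields]{The birational section conjecture over\\ function fields in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the birational section conjecture over every function field in at least two variables, with an arbitrary field of constants and in every characteristic.
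\end{abstract}

\maketitle \setcounter{section}{-1}
\section{Introduction}

For a field $L$, let $\bar L$ be an algebraic closure, let $L^i$ be the perfect closure, and put $G_L=\Aut(\bar L/L)$.
Let $X$ be a smooth projective geometrically connected curve over a field $K$.
A {\it birational section} of $X$ is a continuous homomorphism $s:G_K\to G_{K(X)}$ that splits the restriction map.
It is called {\it geometric} if its image lies in a decomposition group of a closed point $x$ of $X$.
In that case $K(x)\subseteq K^i$, so $x$ is a rational point if $K$ has characteristic zero.
The {\it birational section conjecture} for $K$ says that all birational sections of all such curves are geometric.
It is a variant of the section conjecture of Grothendieck \cite{G}.

Koenigsmann \cite{K} proved it for $p$-adic fields, and Pop \cite{P} showed that a small quotient of the Galois group suffices there.
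Over number fields it was proved for particular curves by Stoll \cite{Sto}, and Stix \cite{Sti} treated sections subject to local conditions.
Sa\"idi and Tyler \cite{S-T} reduced the case of finitely generated extensions of $\Q$ to that of number fields.
Over such fields $K$, Bresciani \cite{B} proved that a section is geometric if it lifts to a birational section over $K(t)$.

In a more geometric direction, Bogomolov, Rovinsky and Tschinkel \cite{BRT} proposed a section conjecture for function fields over $\bar\F_p$.
They proved a version of it for homomorphisms of multiplicative groups.
A Galois section, however, gives only a homomorphism of the $\ell$-adic completions of these groups, whose elements may have divisors with infinite support.

To our knowledge, the conjecture has been open for every infinite finitely generated field of positive characteristic, and also for fields such as $\bar\F_p(t_1,t_2)$ and $\C(t_1,t_2)$.
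We prove it whenever there are at least two variables.

\begin{Thm}\label{main}
Let $k$ be any field, and let $K$ be a finitely generated extension of $k$ of transcendence degree at least $2$.
Then every birational section of every smooth projective geometrically connected curve over $K$ is geometric, and the corresponding closed point is unique.
\end{Thm}

In fact, $K(X)$ may be replaced by an arbitrary extension of $K$.

\begin{Thm}\label{general}
Let $K$ be as in Theorem \ref{main}, let $F/K$ be a field extension, and let $s$ be a continuous section of $G_F\to G_K$.
Then $s(G_K)$ fixes exactly one valuation of $\bar F$ that is trivial on $\bar K$ and has residue field $\bar K$.
\end{Thm}

\begin{Cor}\label{points}
Let $K$ be as in Theorem \ref{main}, and let $X$ be a smooth proper geometrically integral variety over $K$.
Then $G_{K(X)}\to G_K$ has a continuous section if and only if $X(K^i)\neq\emptyset$.
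\end{Cor}

We deduce these statements from one about a small quotient of the Galois group.
Fix a prime $\ell$.
Let $G_L(\ell)$ be the maximal pro-$\ell$ quotient of $G_L$, let $N$ be its Frattini subgroup, and put
$$\Pi_L=G_L(\ell)/[N,[N,N]],$$
where commutator subgroups are closed.

\begin{Thm}\label{core}
Let $k$ be an algebraically closed field of characteristic different from $\ell$, and let $K/k$ be finitely generated of transcendence degree at least $2$.
Let $F/K$ be a field extension such that $\Pi_F\to\Pi_K$ has a continuous section.
Then $F$ has a valuation that is trivial on $K$ and whose residue field is purely inseparable over $K$.
\end{Thm}

The conjecture in \cite{BRT} concerns the still smaller quotient of nilpotency class two, and we do not decide whether that quotient suffices.
Our results also say nothing about global fields.
The bound $2$ cannot be lowered for arbitrary $k$.
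Indeed, $G_{\C(t)}$ is projective, so the curve $x^3+ty^3+t^2z^3=0$ has a birational section, although it has no point over $\C(t)$.

The proof has a local and a global part.
The local part lifts each divisorial valuation of $K$ to $F$.
It is an instance of the method of rigid elements and commuting pairs \cite{W,AEJ,B-T1,T}, and we give a direct argument.
The global part places the Kummer classes of a one-variable subfield of $F$ in a one-variable subfield of $K$.
Such subfields are also central to the reconstruction theorem of \cite{B-T2}.
To deal with infinite supports, we pass to a curve of positive genus and contract all the relevant divisors at once by a map to an abelian variety.

\section{Preliminaries}

A valuation $w$ is a Krull valuation, taken up to equivalence.
We write $\cO_w$ for its ring and $\fm_w$ for its maximal ideal.
We use the following two theorems.

\begin{Thm}\cite[Theorems 3.1.1 and 4.4.2]{E-P}\label{EP} Let $F$ be a field.
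\begin{enumerate}
\item[(a)] If $\fa$ is a proper ideal of a subring $R$ of $F$, then some valuation $w$ of $F$ satisfies $R\subseteq\cO_w$ and $\fa\subseteq\fm_w$.
\item[(b)] If two henselian valuations of $F$ have residue fields that are not separably closed, then one of their rings contains the other.
\end{enumerate}
\end{Thm}

\begin{Thm}\cite[Theorem 4.1]{dJ}\label{dJ}
Every integral projective variety over an algebraically closed field is the image of a smooth integral projective variety under a generically finite morphism.
\end{Thm}

Until Theorem \ref{core} has been proved, $k$, $K$ and $\ell$ are as in that theorem, and all fields contain $k$.
Fix an isomorphism $\Z_\ell(1)\cong\Z_\ell$.
Kummer theory gives
$$H(L):=\Hom_{\rm cont}(G_L,\Z_\ell)=\varprojlim_m L^\times/L^{\times\ell^m}.$$
We write this module additively, and denote the class of $u\in L^\times$ by $[u]$.
It is torsion-free, $\bigcap_m\ell^mH(L)=0$, and $H(L)=H(L^i)$.
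Every element of $H(L)$ is congruent modulo $\ell^mH(L)$ to some $[u]$.
Thus two $\Z_\ell$-linear maps from $H(L)$ to $\Z_\ell$ or to some $H(L')$ are equal if they agree on the classes $[u]$.

Now let $L$ be finitely generated over $k$.
Then $L^\times/k^\times$ is a free abelian group, so $[u]=0$ only for $u\in k^\times$.
If $L'/L$ is finitely generated, then $G_{L'}$ has open image in $G_L$, and we regard $H(L)$ as a submodule of $H(L')$.
Applying this to $k(z)\subseteq L$, we see that
\begin{equation}\label{indep}
\text{for $z\in L\setminus k$, the classes $[z-a]$, $a\in k$, are linearly independent.}
\end{equation}

\begin{Lem}\label{descent}
Let $L\subseteq L'$ be finitely generated over $k$, and let $z\in L'\setminus k$.
If $[z]$ and $[z-1]$ lie in $H(L)$, then $z\in L^i$.
\end{Lem}
\begin{proof}
Let $\tau\in\Aut(\bar L'/L)$.
In $H(L'\cdot\tau L')$ we have $[\tau z]=[z]$ and $[\tau z-1]=[z-1]$.
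So $\tau z=cz$ and $cz-1=c'(z-1)$ with $c,c'\in k^\times$.
Since $z\notin k$, this forces $c=c'=1$.
Hence every $\tau$ fixes $z$.
\end{proof}

A {\it divisorial valuation} of $L$ is the discrete valuation $v$ of a prime divisor on a normal model of $L/k$.
This notion is stable under restriction and prolongation in finite extensions.
Let $L_v$ be the completion, $k(v)$ the residue field, and $\pi$ a uniformizer.
Then
$$H(L_v)=\Z_\ell[\pi]\oplus H(k(v)),$$
and a unit $c$ has class $[\bar c]\in H(k(v))$.
For $y\in H(L)$, let $y_v$ be its image in $H(L_v)$, and let $v(y)$ be the coefficient of $[\pi]$ in $y_v$.
We say that $y$ is {\it unramified} at $v$ if $v(y)=0$, and that $y$ {\it vanishes} at $v$ if $y_v=0$.
The latter means that $v$ splits completely in every finite cyclic extension cut out by $y$.
Both properties persist in finite extensions of $L$.
If $y\cup y'=0$ in $H^2(G_L,\Z/\ell^m)$ for all $m$, then the formula for the tame symbol gives
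\begin{equation}\label{tame}
v(y)\,y'_v=v(y')\,y_v.
\end{equation}

Suppose that $L$ has a smooth projective model $S$.
By purity of the branch locus, the classes unramified at all prime divisors of $S$ form the finitely generated module
\begin{equation}\label{alb}
H^1(S,\Z_\ell)=\Hom(T_\ell\Alb(S),\Z_\ell).
\end{equation}

Finally, we record what a section gives in terms of Kummer theory.
A {\it retraction} for $F/K$ is a $\Z_\ell$-linear map $\sigma:H(F)\to H(K)$ that is left inverse to the natural map and satisfies
$$\sigma[f]\cup\sigma[1-f]=0\quad\text{in }H^2(G_K,\Z/\ell^m)$$
for all $f\in F\setminus\{0,1\}$ and all $m$.

\begin{Lem}\label{retraction}
A continuous section of $\Pi_F\to\Pi_K$ gives a retraction $\sigma$ for $F/K$ with the following property.
For $u\in F^\times$ and $u_0\in K^\times$, there are finite extensions $K'/K$ and $F'/F$ with $K'\subseteq F'$ such that $u$ is an $\ell$-th power in $F'$, $u_0$ is an $\ell$-th power in $K'$, and $F'/K'$ has a retraction compatible with $\sigma$.
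\end{Lem}
\begin{proof}
Let $s:G_K\to\Pi_F$ be induced by the section.
Let $F_1/F$ be a finite elementary abelian $\ell$-extension.
Let $K'/K$ be the Galois extension cut out by the composite $G_K\to\Pi_F\to\Gal(F_1/F)$, and put $F'=F_1K'$.
Then $F'/F$ is elementary abelian, so it corresponds to an open subgroup $\Gamma$ of $\Pi_F$.
We have $s(G_{K'})\subseteq\Gamma$, because $s$ comes from a section.
For the same reason, any $\ell$-th root of an element of $K$ that lies in $F_1$ lies in $K'$.

The group $G_{F'}(\ell)$ contains the Frattini subgroup of $G_F(\ell)$.
Hence every continuous homomorphism from $G_{F'}$ to a pro-$\ell$ group of class at most two factors through $\Gamma$.
The corresponding statement holds for $K'$.
Therefore $y\mapsto y\circ s$ defines a left inverse $H(F')\to H(K')$ of the natural map.
Two characters with values in $\Z/\ell^m$ have zero cup product exactly when they form the superdiagonal of a continuous homomorphism to the group of unitriangular $3\times3$ matrices over $\Z/\ell^m$.
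This group has class two.
So the Steinberg relation $[f]\cup[1-f]=0$ pulls back along $s$, and we have a retraction for $F'/K'$.

Take $F_1=F$ to define $\sigma$, and $F_1=F(u^{1/\ell},u_0^{1/\ell})$ for the second assertion.
\end{proof}

\section{Lifting divisorial valuations}

In this section, $\sigma$ is any retraction for $F/K$, and $v$ is a divisorial valuation of $K$ with uniformizer $\pi$ and unit group $U=\cO_v^\times$.
Define homomorphisms
$$\varphi:F^\times\to H(K_v),\quad \varphi(f)=(\sigma[f])_v,\qquad
\lambda:F^\times\to\Z_\ell,\quad\lambda(f)=v(\sigma[f]).$$
They are trivial on $k^\times$.
Moreover $\lambda=v$ on $K^\times$, and $\varphi(c)=[\bar c]$ for $c\in U$.
Since $K/k$ has transcendence degree at least $2$, we can fix $z\in U$ with $\bar z\notin k$.

Suppose that $\lambda(f)\neq\lambda(g)$.
Then $f+g\neq0$.
Applying \eqref{tame} to $\sigma[-f/g]$ and $\sigma[1+f/g]$, we find that
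\begin{equation}\label{line}
\varphi(f+g)=t\varphi(f)+(1-t)\varphi(g)\quad\text{in }H(K_v)\otimes\Q_\ell
\end{equation}
for some $t\in\Q_\ell$.
We first show that $t$ is $0$ or $1$.

\begin{Lem}\label{dich}
Suppose that $\lambda(f)\neq0$.
Then either $\varphi(f+c)=\varphi(c)$ for all $c\in U$, or $\varphi(f+c)=\varphi(f)$ for all $c\in U$.
\end{Lem}
\begin{proof}
By \eqref{line}, we have $\varphi(f+c)=t_c\varphi(f)+(1-t_c)[\bar c]$ with $t_c=\lambda(f+c)/\lambda(f)$.
Suppose that $t_c\neq0$ for some $c\in U$.
We must show that $t_{c'}=1$ for every $c'\in U$.

Let $d\in U$ satisfy $d-c\in U$, and apply \eqref{line} to $f+d=(f+c)+(d-c)$.
The parameter in \eqref{line} is then $r=t_d/t_c$, and we obtain
\begin{equation}\label{three}
(1-t_d)[\bar d]=r(1-t_c)[\bar c]+(1-r)[\bar d-\bar c].
\end{equation}
Take $d=c(z-a)$ with $a\in k$, so that $d-c=c(z-a-1)$.
By \eqref{indep}, for all but finitely many $a$ the classes $[\bar z-a]$ and $[\bar z-a-1]$ are independent modulo $\Q_\ell[\bar c]$, and $\bar d/\bar c'\notin k$.
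For such an $a$, equation \eqref{three} gives $t_d=1$.

Now apply \eqref{three} to the pair $(d,c')$ in place of $(c,d)$.
It becomes
$$(1-t_{c'})\,[1-\bar d/\bar c']=0.$$
Since $\bar d/\bar c'\notin k$, we get $t_{c'}=1$.
\end{proof}

Applying the lemma to $f/g$ with $c=1$, we obtain
\begin{equation}\label{two}
\varphi(f+g)\in\{\varphi(f),\varphi(g)\}\quad\text{whenever }\lambda(f)\neq\lambda(g).
\end{equation}
Call $f\in F^\times$ {\it small} if $\lambda(f)\neq0$ and $\lambda(1+f)=0$.
This is the first alternative of Lemma \ref{dich}.
If $\lambda(f)\neq0$, then exactly one of $f$ and $1/f$ is small.
The set of small elements contains $\pi$ and is stable under multiplication by $U$.
Let $\fa$ be the additive group that it generates.

\begin{Lem}\label{ideal}
The group $\cO_v+\fa$ is a ring, $\fa$ is a proper ideal of it, and $\varphi(1+g)=0$ for all $g\in\fa$.
\end{Lem}
\begin{proof}
Let $I$ be the set of $g\in F$ such that $c+g\neq0$ and $\varphi(c+g)=\varphi(c)$ for all $c\in U$.
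It contains $0$ and all small elements.
Let $g\in I$, let $h$ be small, and let $c\in U$.

We claim that $g+h\in I$.
By \eqref{two}, the element $e=(c+g)+h$ is nonzero and $\varphi(e)$ is $\varphi(c)$ or $\varphi(h)$.
Suppose that $\varphi(e)=\varphi(h)$, and put $c_1=cz$ and $c_2=c(1-z)$.
Applying \eqref{two} to $c_2+h=e-(c_1+g)$, we find that $\varphi(c_2)$ is $\varphi(h)$ or $\varphi(c_1)$.
The first is impossible because $\lambda(h)\neq0$, and the second because $\bar c_1/\bar c_2\notin k$.
This proves the claim, and it follows that $\fa\subseteq I$.

Next we claim that $gh\in I$.
For every $d\in U$ we have
$$c+gh=(c-dh)+h(d+g).$$
By \eqref{two}, this element is nonzero and $\varphi(c+gh)$ is $\varphi(c)$ or $\varphi(h)+\varphi(d)$.
Comparing $d=1$ with $d=z$, we get $\varphi(c+gh)=\varphi(c)$.

By the two claims, $(1+g)h=gh+h$ lies in $I$.
Since $\lambda((1+g)h)=\lambda(h)\neq0$, it is small.
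Hence $gh=(1+g)h-h\in\fa$.
Thus $\fa$ is closed under multiplication.
It is an $\cO_v$-module, because $U$ generates $\cO_v$ additively.
Finally, $-1\notin I$, so $\fa$ is proper.
\end{proof}

\begin{Lem}\label{lift}
There is a valuation $w$ of $F$ extending $v$ such that
$$\fm_w=\fa,\qquad\lambda(\cO_w^\times)=0,\qquad\varphi(1+\fm_w)=0.$$
\end{Lem}
\begin{proof}
By Lemma \ref{ideal} and Theorem \ref{EP}(a), there is a valuation $w_1$ of $F$ with $\cO_v\subseteq\cO_{w_1}$ and $\fa\subseteq\fm_{w_1}$.
If $\lambda(f)\neq0$, then $f$ or $1/f$ is small.
So $w_1(f)\neq0$, and $f$ is small exactly when $w_1(f)>0$.
In particular $\lambda$ factors through the value group of $w_1$.
Let $\Delta$ be the largest convex subgroup on which $\lambda$ is zero, and let $w$ be the coarsening of $w_1$ by $\Delta$.
Then $\lambda(\cO_w^\times)=0$ and $\fa\subseteq\fm_w$.
Since $\pi\in\fa$, the valuation $w$ extends $v$.

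Let $0\neq g\in\fm_w$.
If $\lambda(g)\neq0$, then $g$ is small.
Suppose that $\lambda(g)=0$.
Since $w_1(g)\notin\Delta$, the convex subgroup generated by $w_1(g)$ contains some $\gamma$ with $\lambda(\gamma)\neq0$.
After subtracting an integer multiple of $w_1(g)$, we may assume that $0<\gamma<w_1(g)$.
Choose $h$ with $w_1(h)=\gamma$.
Then $h$ and $g+h$ are both small, so $g\in\fa$.
Hence $\fm_w=\fa$, and Lemma \ref{ideal} gives the last assertion.
\end{proof}

A valuation is determined by its maximal ideal, so $w$ is unique.
We call it the {\it lift} of $v$.
Suppose that $K'/K$ is finite, that $F'/K'$ has a retraction compatible with $\sigma$, and that $v'$ is a prolongation of $v$ to $K'$ with lift $w'$.
On $F^\times$, the map $\lambda$ attached to $v'$ is a positive integer multiple of the one attached to $v$.
So small elements remain small, and
\begin{equation}\label{compat}
\fm_w\subseteq\fm_{w'}.
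\end{equation}

\begin{Lem}\label{curve}
Let $C$ be a smooth projective curve over $k$ with $k(C)\subseteq F$, and let $y\in H(k(C))$.
Write $\sigma(y)$ for its image under $H(k(C))\to H(F)\to H(K)$.
\begin{enumerate}
\item[(a)] If $w$ is trivial on $k(C)$, then $\sigma(y)$ is unramified at $v$.
\item[(b)] Otherwise $w$ induces the valuation of a point $P\in C(k)$. If $\ord_P(y)=0$, then $\sigma(y)$ vanishes at $v$.
\end{enumerate}
\end{Lem}
\begin{proof}
In case (a), $\lambda$ is zero on $k(C)^\times$, which suffices.
In case (b), the point $P$ exists because $w$ is trivial on $k$.
Choose $u\in k(C)^\times$ with $y\equiv[u]$ modulo $\ell^m$.
Then $\ell^m$ divides $\ord_P(u)$.
Multiplying $u$ by an $\ell^m$-th power, we may assume that $u(P)=1$.
Then $u\in1+\fm_w$ and $\varphi(u)=0$.
Hence $\sigma(y)_v\in\ell^mH(K_v)$ for every $m$.
\end{proof}

\section{Rational places}

We begin with the geometric lemma that controls infinite sets of divisors.

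\begin{Lem}\label{pencil}
Let $S$ be a smooth projective variety over $k$ of dimension at least $2$.
Let $0\neq\alpha\in H^1(S,\Z_\ell)$, and let $\cZ$ be an infinite set of prime divisors of $S$ at which $\alpha$ vanishes.
Then there is a morphism from $S$ onto a smooth projective curve $D$ such that every $y\in H(k(S))$ that vanishes at infinitely many members of $\cZ$ lies in $H(k(D))$.
\end{Lem}
\begin{proof}
Regard $\alpha$ as a linear form on $T_\ell\Alb(S)$ by \eqref{alb}.
The abelian subvarieties whose Tate modules are killed by $\alpha$ are stable under sums.
Let $B$ be the largest one.
Since $\alpha\neq0$, the morphism $\rho:S\to\Alb(S)/B$ is nonconstant.

Let $Z\in\cZ$, and let $\tilde Z\to Z$ be as in Theorem \ref{dJ}.
The pullback of $\alpha$ to $\tilde Z$ is zero at the generic point, hence zero.
So the image of $\Alb(\tilde Z)$ in $\Alb(S)$ lies in $B$, and $\rho(Z)$ is a point.
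If $\dim\rho(S)\geq2$, then the fibers of $\rho$ have codimension at least $2$ on a dense open subset of $S$, and only finitely many divisors can be mapped to points.
Hence $\rho(S)$ is a curve.
Let $S\to D$ be given by the Stein factorization of $\rho$.
Then $k(D)$ is algebraically closed in $k(S)$, and every member of $\cZ$ is a component of a fiber.

Let $y$ be as in the statement, and let $L/k(S)$ be the cyclic extension cut out by $y$ modulo $\ell^m$.
Let $S'$ be the normalization of $S$ in $L$.
Let $k(D')$ be the separable closure of $k(D)$ in $L$, and put $e=[k(D'):k(D)]$.
The generic fiber of $S'\to D'$ is geometrically irreducible.
Therefore all but finitely many fibers of $S'\to D$ have at most $e$ irreducible components.
On the other hand, infinitely many members of $\cZ$ split into $[L:k(S)]$ prime divisors of $S'$, and they lie in infinitely many different fibers.
Thus
$$[L:k(S)]\leq e=[k(S)k(D'):k(S)],$$
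and so $L=k(S)k(D')$.
This holds for every $m$.
Hence $y$ factors through the surjection $G_{k(S)}\to G_{k(D)}$.
\end{proof}

From now on, $F$ is as in Theorem \ref{core} and $\sigma$ is the retraction of Lemma \ref{retraction}.
Fix a divisorial valuation $v_0$ of $K$, with uniformizer $\pi_0$ and lift $w_0$.
It has a unique prolongation to $K^i$.

\begin{Lem}\label{rational}
Let $b\in\cO_{v_0}$ have residue $\bar b\notin k$, and let $f\in b+\fm_{w_0}$.
Then there is a unique $f_0\in K^i$ with residue $\bar b$ at $v_0$ such that
$$\sigma[f-a]=[f_0-a]\quad\text{for all }a\in k.$$
\end{Lem}
\begin{proof}
The class $[f_0]$ determines $f_0$ up to a factor in $k^\times$, and the residue determines that factor.
So only existence has to be proved.

Choose a separable cubic polynomial $h\in k[T]$.
The smooth projective model $C$ of the curve $Y^\ell=h(T)$ has positive genus.
Apply Lemma \ref{retraction} with $u=h(f)$ and $u_0=h(b)$.
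By \eqref{compat}, our hypothesis still holds for $F'/K'$ and a prolongation of $v_0$.
By Lemma \ref{descent}, an element $f_0\in K'^{\,i}$ as in the statement lies in $K^i$.
The rest of the proof uses only that $\sigma$ is a retraction.
We may therefore assume that $h(f)$ is an $\ell$-th power in $F$ and that $h(b)$ is an $\ell$-th power in $K$.

Choose $\ell$-th roots of $h(f)$ and $h(b)$ with the same residue at $w_0$.
They define $k$-embeddings
$$\iota:k(C)\to F,\quad T\mapsto f,\qquad\iota_0:k(C)\to K,\quad T\mapsto b.$$
Since $\bar b$ is transcendental over $k$, the valuation $w_0$ is trivial on both images, and the two embeddings induce the same map to the residue field.
Thus $\iota(u)/\iota_0(u)\in1+\fm_{w_0}$ for all $u\in k(C)^\times$.
By Lemma \ref{lift},
\begin{equation}\label{atv0}
\sigma(\iota y)_{v_0}=(\iota_0y)_{v_0}\quad\text{for all }y\in H(k(C)).
\end{equation}
The right side is the image of $y$ under the injection $H(k(C))\to H(k(v_0))$.
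Choose $0\neq\beta\in H^1(C,\Z_\ell)$, and put
$$\alpha=\sigma(\iota\beta),\qquad y_a=\sigma[f-a]\quad(a\in k).$$
By \eqref{atv0}, we have $\alpha\neq0$ and $(y_a)_{v_0}=[\bar b-a]$.
By \eqref{indep}, the $y_a$ are linearly independent.

By Theorem \ref{dJ}, some finite extension of $K$ has a smooth projective model $S$.
We regard $\alpha$ and the $y_a$ as elements of $H(k(S))$.
A prime divisor $Z$ of $S$ induces a divisorial valuation of $K$, whose lift we denote by $w_Z$.
Let $\cZ$ be the set of those $Z$ for which $w_Z$ is nontrivial on $k(f)$, or equivalently on $\iota k(C)$.
For $Z\in\cZ$, let $P_Z\in\P^1(k)$ be the value of $f$ at $w_Z$.
Lemma \ref{curve} gives the following facts.
\begin{enumerate}
\item[(1)] The class $\alpha$ lies in $H^1(S,\Z_\ell)$ and vanishes at every $Z\in\cZ$.
\item[(2)] The class $y_a-y_{a'}$ is unramified at $Z$, unless $Z\in\cZ$ and $P_Z\in\{a,a'\}$.
\item[(3)] The class $y_a$ vanishes at every $Z\in\cZ$ with $P_Z\notin\{a,\infty\}$.
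\end{enumerate}

Suppose that the set $\Omega=\{P_Z\,|\,Z\in\cZ\}$ is finite.
By (2), we then have $y_a-y_{a'}\in H^1(S,\Z_\ell)$ for all $a,a'\in k\setminus\Omega$.
This is impossible, because the $y_a$ are independent and $H^1(S,\Z_\ell)$ is finitely generated.
Hence $\Omega$ is infinite, and so is $\cZ$.
By (1), (3) and Lemma \ref{pencil}, there is a curve $D$ with $k(D)\subseteq k(S)$ such that
$$y_a\in H(k(D))\quad\text{for all }a\in k.$$

Let $v_1$ be a prolongation of $v_0$ to $k(S)$.
If $v_1$ were nontrivial on $k(D)$, then the map $H(k(D))\to H(k(S)_{v_1})$ would factor through $H(k((t)))\cong\Z_\ell$.
But its image contains the independent classes $[\bar b-a]$.
So $v_1$ is trivial on $k(D)$, and reduction embeds $k(D)$ in $k(v_1)$.
The resulting injection $H(k(D))\to H(k(v_1))$ sends $y_a$ to $[\bar b-a]$.
By Lemma \ref{descent}, $\bar b$ is the residue of some $f_0\in k(D)^i$.
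The classes $y_a$ and $[f_0-a]$ have the same image in $H(k(v_1))$, so they are equal.
Finally, $y_0$ and $y_1$ lie in $H(K)$, so $f_0\in K^i$ by Lemma \ref{descent}.
\end{proof}

We can now construct the valuation.
It is a coarsening of the lift of a second divisorial valuation.

\begin{proof}[Proof of Theorem \ref{core}]
Let $v\neq v_0$ be a divisorial valuation of $K$, and let $\pi$, $\lambda$ and $w$ be attached to it as in Section 2.
The valuation ring $\cO=\cO_w[1/\pi]$ contains $K$.
Its maximal ideal contains every $g$ with $w(g)>m\,w(\pi)$ for all $m\geq1$.
We show that every $x\in\cO^\times$ has residue purely inseparable over $K$.

Replacing $x$ by $1/x$ if necessary, assume that $x\in\cO_{w_0}$.
Choose $b_1\in\cO_{v_0}$ with residue outside $k$.
Lemma \ref{rational} applies to $b_1+\pi_0x$.
The assignment $f\mapsto f_0$ commutes with Frobenius powers.
Hence there is a power $q$ of the characteristic, with $q=1$ in characteristic zero, such that
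$$f=(b_1+\pi_0x)^q\quad\text{satisfies}\quad f_0\in K.$$
It suffices to prove that $f-f_0$ lies in the maximal ideal of $\cO$.

Let $c\in1+\fm_{v_0}$.
Lemma \ref{rational} also applies to $f/c$.
The elements $(f/c)_0$ and $f_0/c$ have the same class in $H(K)$ and the same residue at $v_0$, so they are equal.
Taking $a=1$ in that lemma and adding $[c]$, we obtain
\begin{equation}\label{allc}
\sigma[f-c]=[f_0-c]\quad\text{for all }c\in1+\fm_{v_0}.
\end{equation}
By weak approximation, there are $c_m\in1+\fm_{v_0}$ with $v(f_0-c_m)=m$ for all $m\geq1$.
Then $v(c_{m+1}-c_m)=m$, and $\lambda(f-c_m)=m$ by \eqref{allc}.
Put
$$g=\frac{f-c_{m+1}}{c_{m+1}-c_m},\qquad\text{so that}\qquad 1+g=\frac{f-c_m}{c_{m+1}-c_m}.$$
We have $\lambda(g)=1$ and $\lambda(1+g)=0$.
So $g$ is small, and $g\in\fm_w$.
Therefore $w(f-c_{m+1})>m\,w(\pi)$, and hence $w(f-f_0)>m\,w(\pi)$.
This holds for all $m$, as required.
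\end{proof}

We now allow $k$ to be an arbitrary field.

\begin{proof}[Proof of Theorem \ref{general}]
Put $K_1=K\bar k\subseteq\bar K$.
It is finitely generated over $\bar k$ of transcendence degree at least $2$, and $G_{K_1}$ is normal in $G_K$.
Let $M\subseteq\bar F$ be the fixed field of $s(G_{K_1})$.
Then $M$ is perfect, it contains $K_1^i$, and $G_M\to G_{K_1}$ is an isomorphism.

Choose a prime $\ell$ different from the characteristic, and apply Theorem \ref{core} to $M/K_1$.
We obtain a valuation $w$ of $M$ that is trivial on $K_1$ and has residue field $K_1^i$.
Every finite extension of $M$ has the form $ML$, where $L/K_1^i$ is finite of the same degree.
A prolongation of $w$ to $ML$ has residue degree at least $[L:K_1^i]$.
By the fundamental inequality, it is the only prolongation.
Thus $w$ is henselian.
Its prolongation $\tilde w$ to $\bar F$ is trivial on $\bar K$, has residue field $\bar K$, and is fixed by $s(G_{K_1})$.

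Let $\tilde w'$ be another valuation with these three properties.
Its restriction $w'$ to $M$ is henselian.
The residue field of $w'$ is fixed by $G_{K_1}$, so it equals $K_1^i$, which is not separably closed.
By Theorem \ref{EP}(b), the rings $\cO_w$ and $\cO_{w'}$ are comparable.
The smaller one is the inverse image of a valuation ring of the residue field of the larger one.
That valuation ring contains $K_1^i$, so it is the whole residue field.
Hence $w'=w$ and $\tilde w'=\tilde w$.

Since $s(G_K)$ normalizes $s(G_{K_1})$, each translate of $\tilde w$ under $s(G_K)$ has the same three properties.
So $s(G_K)$ fixes $\tilde w$, and the uniqueness has already been shown.
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
Given a section $s$, let $\tilde w$ be as in Theorem \ref{general}.
The residue field of its restriction to $K(X)$ is fixed by $G_K$, so it lies in $K^i$.
Since $X$ is proper, the center of $\tilde w$ gives a point of $X(K^i)$.

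Conversely, suppose that $X(K^i)\neq\emptyset$, and let $d=\dim X$.
Expansion in local parameters at a $K^i$-point embeds $K(X)$ in the Hahn series field $E=K^i((\Q^d))$, with $\Q^d$ ordered lexicographically.
This field is maximally complete, with divisible value group and perfect residue field.
So $G_E\to G_K$ is an isomorphism, and $G_E\to G_{K(X)}$ gives a section.
\end{proof}

Finally, let $X$ be a curve and put $F=K(X)$.
The valuations of $\bar F$ that are trivial on $\bar K$ and have residue field $\bar K$ are exactly those lying over closed points of $X$.
Their stabilizers are the decomposition groups.
Theorem \ref{main} is therefore a special case of Theorem \ref{general}.

\end{document}
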